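# First-Fit beats 17/10 in random order

Claude

*Autonomous unpublished manuscript*

## Abstract

The worst-case ratio of First-Fit for bin packing is 17/10. We show that its asymptotic ratio is at most 21/16 = 1.3125 when the items arrive in uniformly random order. This answers the question of whether random order helps First-Fit. The same proof lowers the upper bound for Best-Fit from about 3/2 − 10⁻⁹ to 21/16. For both algorithms we also prove a lower bound of 1.1564, and we show that the worst ratio over stationary ergodic inputs is exactly 4/3.

## 1. Introduction

Items with sizes in (0,1] arrive one at a time and must be packed into unit bins. **First-Fit** (FF) puts each item into the oldest bin where it fits. **Best-Fit** (BF) uses the fullest such bin. Both open a new bin only when necessary. Kenyon [K] defined the *random-order ratio*

$$RR(A)=\limsup_{m\to\infty}\ \sup_{I:\ \mathrm{OPT}(I)=m}\frac{\mathbb E_\sigma[A(I_\sigma)]}{m},$$

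where $I_\sigma$ is the list $I$ in uniformly random order.

### Previous results

Both algorithms have asymptotic worst-case ratio 17/10 [JDUGG]. Random order does not always help: Next-Fit [CCRZ] and Worst-Fit [FR18] keep their worst-case ratio of 2.

For **First-Fit**, I know of no previous upper bound on $RR$ below 17/10. The entry for First-Fit is blank in the table of random-order ratios of Albers, Khan and Ladewig [AKL, Table 1]. See also Gupta and Singla [GS, §4.2].

For **Best-Fit**, Kenyon proved $1.08\le RR(\mathrm{BF})\le 3/2$. Hebbar, Khan and Sreenivas [HKS] improved the upper bound to $3/2-\varepsilon$, with $\varepsilon\approx10^{-9}$. The lower bound was raised to 1.10 [AKL], to 1.144 [HKS], and to 1.15582656 by Epstein and Levin [EL]. Ayyadevara et al. [ADKS] showed that the ratio is 1 when all items exceed 1/3. The recent lower bound of 1.5 in [NANR] concerns the absolute ratio, which allows small values of OPT.

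### New results

Throughout, $A$ is either FF or BF.

**Theorem 1.** $RR(A)\le 21/16$. On instances whose items all exceed $1/3$, the random-order ratio is $1$.

**Theorem 2.** For every stationary ergodic sequence $X_1,X_2,\dots$ of item sizes, almost surely
$$\limsup_{n\to\infty}\frac{A(X_1,\dots,X_n)}{\mathrm{OPT}(X_1,\dots,X_n)}\le\frac43 .$$
The constant $4/3$ cannot be lowered.

**Theorem 3.** Let $\kappa=5-12\ln(3/2)$. Then
$$RR(A)\ge\frac12+\frac{2(3-\kappa)}{9-2\kappa}>1.1564 .$$

The second sentence of Theorem 1 is new only for FF. The exact values of $RR(\mathrm{FF})$ and $RR(\mathrm{BF})$ remain open.

### Method

We use the main idea of [HKS]: combine weight functions with a count of short patterns, or *gadgets*, in the random sequence. As in [K], we also use the fact that each time interval contains a proportional share of the instance.

The analyses in [K] and [HKS] cut the sequence at the last time an item of size at most 1/3 enters a bin that is at most half full. For BF, all other bins are then more than 2/3 full. For FF, nothing follows about the younger bins.

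We replace this cut by a deterministic decomposition into windows, found by a pigeonhole argument over scales. In each window, either almost all new bins are more than 4/5 full, or there is a single threshold $g$ such that almost all new bins are filled above $1-g$ by items of size at least $g$. Each window then gets its own weight function. This gives 4/3, and counting gadgets improves it to 21/16.

## 2. A deterministic decomposition

We identify items with their sizes. The *gap* of a bin is 1 minus its load. Items arrive at distinct times in $(0,1]$. For a time interval $W$ and a function $f$ on items, $f(W)$ is the sum of $f$ over the items arriving in $W$. Their total size is $\mathrm{vol}(W)$, and $|W|$ is the length of $W$.

Call a set of items **$g$-saturated** if every item has size at least $g$ and the total size lies in $(1-g,1]$.

Fix thresholds $1/5=g_0<g_1<\dots<g_K=1$. A bin is *in cell $k$* if its gap lies in $[g_{k-1},g_k)$. For $W=(s,t]$ define three quantities.

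- $N_0(W)$ is the number of bins opened in $W$ whose load at time $t$ exceeds $4/5$.
- $N_k(W)$, for $k\ge1$, is the number of bins opened in $W$ whose contents at time $t$, listed in arrival order, begin with a $g_k$-saturated set.
- $e_k(W)$, for $k\ge 1$, is the number of items in $W$ with size in the open interval $(g_{k-1},g_k)$. Put $e_0=0$.

**Lemma 4.** Suppose at most $v$ items larger than $1/5$ arrive in $W=(s,t]$. Suppose that at time $t$ each cell contains either at most $d$ bins or at least $v+2$ bins. Then for some $k\in\{0,\dots,K\}$, the number of bins opened in $W$ is at most $N_k(W)+e_k(W)+Kd$.

*Proof.* If every cell contains at most $d$ bins, take $k=0$. Otherwise let $k$ be the highest cell with at least $v+2$ bins. At most $Kd$ bins have gap at least $g_k$ at time $t$.

We first find a bin in cell $k$ that receives nothing during $W$. Let $U$ be the set of bins that have gap at least $1/5$ at time $t$ and receive no item larger than $1/5$ during $W$. Any item placed in a bin of $U$ during $W$ fits into every existing bin of $U$.

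Let $B$ be the first bin of $U$ to receive an item during $W$, if there is one. Just after this placement, $B$ is the oldest existing bin of $U$ (for FF) or strictly the fullest (for BF). For the rest of $W$, no further bin of $U$ can be opened, and $B$ remains preferred to the others. So at most one bin of $U$ receives items during $W$. (A similar observation about tiny items appears in [HKS].)

Cell $k$ contains at least two bins of $U$, so one of them, $B^*$, receives nothing during $W$. It was opened before $W$ and has a constant gap $r\in[g_{k-1},g_k)$ throughout $W$.

Now take a bin opened in $W$ whose gap at time $t$ is below $g_k$. Consider the shortest initial segment of its contents with total size above $1-g_k$. Each item $x$ of this segment either opened the bin or entered it while its gap was at least $g_k>r$. If $x\le r$, both algorithms would have preferred $B^*$, which is older and strictly fuller. Hence $x>r\ge g_{k-1}$.

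The segment is therefore $g_k$-saturated unless it contains one of the items counted by $e_k(W)$. ∎

Fix $\varepsilon\in(0,1)$ and put $R=\lceil 11K/\varepsilon\rceil$. A *grid point* is a multiple of $R^{-K-1}$ in $[0,1]$. Let $\mathcal W$ be the finite family of intervals $(s,t]$ with grid points $s<t$.

**Proposition 5.** Let $m\ge2R^{K+1}$ and $\rho>0$ be real numbers. Suppose that for all $W\in\mathcal W$ and all $0\le k\le K$:

1. $\mathrm{vol}(W)\le2|W|m$;
2. $e_k(W)\le2\varepsilon|W|m$;
3. $N_k(W)\le(\rho+\varepsilon)|W|m$.

Then $A$ uses at most $(\rho+5\varepsilon)m$ bins.

*Proof.* Let $t\ge1/R$ be a grid point, and count the bins in each of the $K$ cells at time $t$. The $K+1$ intervals
$$(11\ell m/R,\ 11\ell m],\qquad \ell=R^{-1},R^{-2},\dots,R^{-K-1},$$
are disjoint. Choose $\ell$ so that its interval contains none of the $K$ counts, and put $W=(t-\ell,t]$.

By condition 1, at most $v=10\ell m$ items larger than $1/5$ arrive in $W$. Since $\ell m\ge2$, we have $11\ell m\ge v+2$. So Lemma 4 applies with $d=11\ell m/R\le\varepsilon\ell m/K$. It shows that at most $(\rho+4\varepsilon)\ell m$ bins are opened in $W$.

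Start with $t=1$ and repeatedly replace $t$ by $t-\ell$, until $t<1/R$. The resulting windows are disjoint and account for at most $(\rho+4\varepsilon)m$ bins.

At any time at most one bin has load at most $1/2$. So the remaining interval $(0,t]$ accounts for at most $2\,\mathrm{vol}((0,t])+1\le4m/R+1\le\varepsilon m$ bins. ∎

## 3. Weights and gadgets

Fix an instance $I$ with $\mathrm{OPT}(I)=m$, and a number $g\in(1/5,1]$ with $g\ne1/4$. Fix an optimal packing and delete all items smaller than $g$. Call the resulting bins *reduced*. Each has at most four items, and an item larger than $1-g$ is alone in its reduced bin.

A reduced bin is **tame** if it has exactly three items, each smaller than $2g$. Its items are also called tame. Let $T$ be the number of tame bins. We use two facts.

- Two items of the same tame bin have total size at most $1-g$.
- Every tame item is smaller than $1/2$, because it is smaller than $2g$ and at most $1-2g$.

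A **gadget** is a pair of tame items with total size above $1-g$.

**Lemma 6.** There are functions $w_1,w_2:I\to[0,2]$ with the following properties.

(a) $w_1(I)\le \frac54m+\frac14T$, and every $g$-saturated set has $w_1$-weight at least $1$.

(b) $w_2(I)\le\frac43m-\frac13T$. Every gadget has $w_2$-weight $2/3$, and every other $g$-saturated set has $w_2$-weight at least $1$.

*Proof.* Items smaller than $g$ get weight $0$ and are ignored below.

(a) First let $g>1/4$. Give weight $1$ to items larger than $1-g$ and weight $1/2$ to the others. Saturated sets have weight at least $1$. A reduced bin has at most three items. If it has three, it is tame, because $1-2g<2g$, and its weight is $3/2$. Otherwise its weight is at most $1$.

Now let $g<1/4$, and put $\delta=1-4g\in(0,g)$. Write each size as $x=qg+r$ with $q\ge1$ an integer and $0\le r<g$. Define
$$4w_1(x)=q+\min(1,r/\delta).$$
This is the mixed-integer rounding function from integer programming.

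Consider a saturated set. Round each item with $r\ge\delta$ up to $(q+1)g$, which does not change its weight. Let $Q$ and $D$ be the sums of the quotients and remainders after rounding. The set has weight $(Q+D/\delta)/4$, and
$$Qg+D>1-g=3g+\delta .$$
If $Q\ge4$, the weight is at least $1$. If $Q\le3$, then $D>(3-Q)g+\delta\ge(4-Q)\delta$, and again the weight is at least $1$.

Next consider a reduced bin, without rounding. Its quotients sum to at most $4$. If they sum to $4$, the remainders sum to at most $\delta$, so the weight is at most $5/4$. Otherwise a bin with $j$ items has $j\le3$ and weight at most $(3+j)/4$. This exceeds $5/4$ only if $j=3$. In that case all quotients equal $1$, so the bin is tame, and its weight is at most $3/2$.

(b) Assign weights according to the reduced bin containing the item.

| Reduced bin | Weights of its items |
|---|---|
| one item | 1 |
| two items | 2/3, 2/3 |
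| three items, tame | 1/3, 1/3, 1/3 |
| three items, not tame | 2/3 for a largest item, 1/3 for the others |
| four items | 1/3 each |

The bound on $w_2(I)$ and the weight of a gadget are immediate. A saturated set with one item has weight $1$, and one with at least three items has weight at least $1$.

A non-tame item of weight $1/3$ shares its reduced bin with other items of total size at least $3g$. Its size is therefore at most $1-3g<2g$. In particular, all items of weight $1/3$ are smaller than $2g$.

A saturated pair of weight below $1$ consists of two items of weight $1/3$. If either were non-tame, their total size would be below $(1-3g)+2g=1-g$. So the pair is a gadget. ∎

Generate the random order by giving the items independent uniform arrival times in $(0,1]$. Below, $o(\cdot)$ refers to $m\to\infty$ and is uniform in $I$ and $g$. "With high probability" means with probability $1-o(1)$.

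The *span* of a gadget is the closed time interval between the arrivals of its two items. Let $Z(W)$ be the maximum number of gadgets whose spans are pairwise disjoint and contained in $W$.

**Lemma 7.** For each fixed interval $W$, with high probability $Z(W)\le\frac34|W|T+o(m)$.

*Proof.* This is trivial if $T\le\sqrt m$, so assume $T>\sqrt m$.

First consider independent uniform draws from the $3T$ tame items. Let $\tau$ be the number of draws until some two draws have total size above $1-g$. We claim that
$$\Pr[\tau>j]\ge(2/3)^{j-1}\qquad(j\ge1).\tag{1}$$

Generate each of $j$ draws by choosing a tame bin and then one of three positions: largest, middle or smallest. Condition on the chosen bins. Single out a draw whose bin has the largest middle item, and let $a\ge b$ be the two largest items of that bin.

With probability $(2/3)^{j-1}$, none of the other draws takes the largest position. Those draws are then at most $b$, and the singled-out draw is at most $a$. Any two draws sum to at most $a+b\le1-g$. This proves (1).

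By (1), $\tau$ stochastically dominates a fixed distribution with mean $1+\sum_{j\ge1}(2/3)^{j-1}=4$. Among $p$ draws, consider the maximum number of pairs with total above $1-g$ and disjoint spans. It is attained greedily, by taking a pair that finishes first and restarting. The elementary renewal theorem, applied to the fixed distribution, bounds its expectation by $p/4+o(p)$.

Now take $p=\lfloor m^{1/8}\rfloor$, and condition on the number $M$ of tame items in $W$. In arrival order they form a uniform sample without replacement. Cut the sample into blocks of length $p$ and a remainder.

Each block is distributed as $p$ independent draws conditioned on being distinct. That event has probability at least $1-p^2/(3T)=1-o(1)$. In a family of disjoint spans, at most one span crosses each cut. Hence
$$\mathbb E[Z(W)\mid M]\le(1/4+o(1))M+M/p+p .$$
Since $\mathbb EM=3|W|T$, we get $\mathbb EZ(W)\le\frac34|W|T+o(m)$.

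Finally, $Z(W)$ is a function of $3T\le3m$ independent arrival times, and changing one of them changes it by at most $1$. By McDiarmid's bounded differences inequality, it exceeds its mean by $m^{2/3}$ with probability at most $\exp(-2m^{1/3}/3)$. ∎

## 4. Proof of Theorem 1

Fix $\varepsilon\in(0,1)$ and let $m=\mathrm{OPT}(I)$. At most $4m$ items exceed $1/5$. Sort them, and take every $(\lfloor\varepsilon m\rfloor+1)$-th size as a threshold, together with $1/5$ and $1$. Then $K\le4/\varepsilon+1$, and each open interval $(g_{k-1},g_k)$ contains at most $\varepsilon m$ items.

The thresholds do not depend on the arrival order. The number of pairs $(W,k)$ is bounded in terms of $\varepsilon$, and so is $1/|W|$. It therefore suffices to verify the conditions of Proposition 5 with high probability for each fixed pair.

If $f:I\to[0,2]$ satisfies $f(I)\le2m$, then $f(W)$ has mean $|W|f(I)$ and variance at most $4m$. By Chebyshev's inequality, with high probability
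$$f(W)\le|W|f(I)+m^{2/3}.\tag{2}$$
This gives conditions 1 and 2. It also gives $N_0(W)\le\frac54\mathrm{vol}(W)\le\frac54|W|m+o(m)$.

For $k\ge1$, apply Section 3 with $g=g_k$. If $g_k=1/4$, take $g$ slightly smaller instead. Since $I$ is finite, we can do this so that every $g_k$-saturated subset of $I$ remains $g$-saturated.

All items of the saturated sets counted by $N_k(W)$ arrive in $W$. Lemma 6(a) gives
$$N_k(W)\le w_1(W).\tag{3}$$

Now consider the counted bins whose saturated set is a gadget. This gadget consists of the first two items of the bin. Between their arrivals the bin holds a single item smaller than $1/2$, so no tame item can open another bin. These gadgets therefore have pairwise disjoint spans. Lemma 6(b) gives
$$N_k(W)\le w_2(W)+\tfrac13Z(W).\tag{4}$$

Add $1/4$ of (3) to $3/4$ of (4). By (2) and Lemma 7, with high probability
$$N_k(W)\le|W|\left[\frac{5m+T}{16}+\left(m-\frac T4\right)+\frac{3T}{16}\right]+o(m)=\frac{21}{16}|W|m+o(m).$$

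Proposition 5 now gives $A(I_\sigma)\le(21/16+5\varepsilon)m$ with high probability. Since always $A(I_\sigma)\le2m+1$, and $\varepsilon$ is arbitrary, $RR(A)\le21/16$.

Suppose next that all items exceed $1/3$. A bin with load above $4/5$ is then $g_0$-saturated. For each $k\ge0$, form the reduced bins for $g=g_k$. Each has at most two items. Give weight $1$ to an item alone in its reduced bin, and weight $1/2$ to each item of a two-item reduced bin. The total weight is at most $m$, and every $g_k$-saturated set has weight at least $1$. By (2), Proposition 5 applies with $\rho=1$. ∎

## 5. Proof of Theorem 2

**Upper bound.** For $g\in(1/5,1]$, put $w_g(x)=0$ if $x<g$. For $x\ge g$ put
$$w_g(x)=\begin{cases}1/3&\text{if }x\le(1-g)/2,\\ 2/3&\text{if }(1-g)/2<x\le1-g,\\ 1&\text{if }x>1-g.\end{cases}$$
Every $g$-saturated set has weight at least $1$.

Every feasible bin has weight at most $4/3$. To see this, consider its items of size at least $g$. If there are four, each is at most $1-3g<(1-g)/2$. If there are three, any two sum to at most $1-g$, so the weights are at most $2/3,1/3,1/3$. If there are two, neither exceeds $1-g$. A single item has weight at most $1$.

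By Kingman's subadditive ergodic theorem, $\mathrm{OPT}(X_1,\dots,X_n)/n$ converges almost surely to a constant $c$. Let item $i$ arrive at time $i/n$, and put $m=cn$. By Birkhoff's theorem, $f(W)/n\to|W|\,\mathbb Ef(X_1)$ almost surely, for each fixed $W$ and bounded measurable $f$. In particular $c\ge\mathbb EX_1>0$ and $\mathbb Ew_g(X_1)\le4c/3$.

Choose finitely many thresholds with $\Pr[g_{k-1}<X_1<g_k]\le\varepsilon c$. We have $N_0(W)\le\frac54\mathrm{vol}(W)$, and $N_k(W)\le w_{g_k}(W)$ for $k\ge1$. So almost surely, Proposition 5 applies with $\rho=4/3$ for all large $n$. Let $\varepsilon\to0$ along a sequence.

**Tightness.** Fix an integer $p\ge1$ and let $\eta=1/(100p)$. Put
$$a_i=\tfrac38+i\eta,\qquad b_i=\tfrac38-i\eta,\qquad s=\tfrac14+\eta .$$
Repeat the period consisting of $a_1,b_1,\dots,a_{3p},b_{3p}$ followed by $3p$ copies of $s$.

Every item exceeds $1/4$, while each group $(a_i,b_i)$ or $(s,s,s)$ leaves a gap of at most $1/4$. So both algorithms use $4p$ bins per period. Since $a_i+b_{i+1}+s=1$, a period can be packed into $3p+1$ bins.

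A uniformly random starting phase makes the sequence stationary and ergodic. With positive probability it starts at $a_1$, and the limiting ratio is then at least $4p/(3p+1)$. This tends to $4/3$. ∎

## 6. Proof of Theorem 3

As in [K, AKL], we start from independent samples. We use geometrically separated perturbations, as in [JDUGG, FR16].

### The instance

Let $\xi_1,\xi_2,\dots$ be independent and uniform on $(0,3)$. If $\xi_i<2$, item $i$ has type S and *rank* $\xi_i/2$. Otherwise it has type H and rank $3-\xi_i$.

Among the first $n$ items, the one with the $j$-th smallest rank gets the perturbation $\delta=4^{j-n}/100$. Its size is $1/4+\delta$ for type S and $1/2-2\delta$ for type H. Call this list $I_n$.

Any two items fit together, and no four do. Three items fit exactly when they are SSS, or they are HSS and the H has the highest rank of the three. Thus $\mathrm{OPT}(I_n)\ge n/3$.

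Also $\mathbb E\,\mathrm{OPT}(I_n)=n/3+o(n)$. Indeed, split the ranks into $p$ equal intervals, and match each H in interval $i+1$ with two S items in interval $i$ while supplies last. By the law of large numbers, the expected number of leftover items is $O(n/p)+o(n)$. Now let $p\to\infty$.

Given the multiset of sizes, the order of $I_n$ is uniform. Put
$$z=\frac{3-\kappa}{9-2\kappa}=0.328201\ldots$$
By averaging over multisets, it suffices to prove
$$\mathbb E\,A(I_n)\ge\frac n3\left(\frac12+2z\right).\tag{5}$$

### The packing process

A two-item bin accepts a new item exactly when the item's value $\xi$ is below a threshold $\theta$. Call a bin *mixed* if its first two items are one H and one S.

- For HH, $\theta=0$.
- For a mixed bin whose H has rank $c$, we have $\theta=2c$ if $c$ exceeds the rank of the S, and $\theta=0$ otherwise.
- For SS with larger rank $s$, we have $\theta=3-s$.

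Among two-item bins with $\theta>0$, mixed bins are fuller than SS bins. Within either kind, the order of the loads is determined by the highest rank in each bin. So the decisions of both algorithms depend only on the values $\xi_i$ seen so far, and not on $n$. We may therefore run the process forever.

There is at most one single-item bin, and it is both the youngest and the least full. Both algorithms thus use a two-item bin whenever possible. Let $\gamma<3$ be the largest threshold among the current two-item bins, or $0$ if there are none. An item becomes the first or second item of a bin exactly when $\xi>\gamma$.

Give weight $1/2$ to each H and weight $z$ to each S. Fix $j$, and let $\varphi_j$ be the final weight of the $j$-th bin. Let $t_1<t_2$ be the indices of its first two items; these are almost surely finite. Let $\mathcal G_j$ be generated by $t_1$, $t_2$, and all $\xi_t$ with $t<t_2$ and $t\ne t_1$.

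**Claim.** $\mathbb E[\varphi_j\mid\mathcal G_j]\le1$.

*Proof.* Let $\gamma_i$ be the value of $\gamma$ just before item $t_i$. Between $t_1$ and $t_2$, no two-item bin is created, and the evolution of the older bins does not depend on $\xi_{t_1}$. Hence $\gamma_2\le\gamma_1$, and both are determined by $\mathcal G_j$. Given $\mathcal G_j$, the values $\xi_{t_1}$ and $\xi_{t_2}$ are independent and uniform on $(\gamma_1,3)$ and $(\gamma_2,3)$.

Put $\Delta=(1-3z)/2>0$. The choice of $z$ gives $\kappa(1/2-z)=3\Delta$. Condition further on the types of the two items.

*HH.* The weight is $1$.

*Mixed.* The rank of the S is uniform on an interval ending at $1$. The rank of the H is independent of it and uniform on an interval starting at $0$. So the H has the higher rank with probability at most $1/2$. Only then can the bin receive a third item, which must be an S. The expected weight is at most $1/2+3z/2=1-\Delta$.

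*SS.* Here $\gamma_2\le\gamma_1<2$. Let $s$ be the larger rank. Until this bin receives a third item, every S fits into it, so every younger two-item bin is HH. Every older two-item bin has threshold at most $\gamma_2$. During this period, any item with $\gamma_2<\xi<3-s$ therefore enters this bin.

So the third item can be an H only if the first item after $t_2$ in this range is an H. That has probability
$$\frac{1-s}{3-s-\gamma_2}=\frac{Y}{Y+2},\qquad\text{where } Y=\frac{1-s}{1-\gamma_2/2}.$$
The two ranks are independent and uniform on $(\gamma_1/2,1)$ and $(\gamma_2/2,1)$. Since $\gamma_1\ge\gamma_2$, the variable $Y$ is stochastically at most the minimum of two independent uniform variables on $(0,1)$. The probability of an H as third item is thus at most
$$\int_0^1\frac{y}{y+2}\,2(1-y)\,dy=5-12\ln\frac32=\kappa .$$
The expected weight is at most $3z+\kappa(1/2-z)=1+\Delta$.

Finally, let $\pi_i\le2/3$ be the probability, given $\mathcal G_j$, that item $t_i$ is an S. Then
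$$\Pr[\text{mixed}\mid\mathcal G_j]-\Pr[\text{SS}\mid\mathcal G_j]=\pi_1\left(1-\tfrac32\pi_2\right)+\pi_2\left(1-\tfrac32\pi_1\right)\ge0 .$$
This proves the claim. ∎

The event $O_j$ that bin $j$ is opened by one of the first $n$ items belongs to $\mathcal G_j$. The first $n$ items lie in such bins and have expected total weight $n(1/6+2z/3)$. Hence
$$\frac n3\left(\frac12+2z\right)\le\sum_j\mathbb E[\varphi_j\mathbf 1_{O_j}]\le\sum_j\Pr[O_j]=\mathbb E\,A(I_n).$$
This proves (5) and Theorem 3. ∎
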